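\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def \C {\mathbb{C}}
\def \R {\mathbb{R}}
\def \PP {\mathbb{P}}
\def \DD {\mathbb{D}}
\def \TT {\mathbb{T}}
\def \EE {\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{Algebroid Curves on the Complements of Hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An algebroid curve of degree $d$ is a holomorphic map from a $d$-sheeted ramified cover of $\C$. We prove that the nonconstant algebroid curves of degree at most $d$ which omit $r$ hyperplanes in general position in $\PP^n$ all lie in one hypersurface as soon as $r\geq n+10^5d\log r$. The expected threshold is $n+2d$, while earlier bounds were of order at least $dn$. We obtain the threshold $n+2d$ exactly in the plane, and we show that $2n+22d$ very general hyperplanes leave no nonconstant algebroid curve of degree at most $d$. The first two results hold for hypersurface sections of any projective variety. The proofs rest on Siu's bigness criterion and on an approximation lemma for harmonic maps from ramified covers of a disc.
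\end{abstract}

\section{Introduction}
This article concerns the number of hyperplanes that a $d$-valued holomorphic curve in $\PP^n$ can omit. Two cases are classical. For $d=1$, Borel's lemma \cite{Bo} shows that an entire curve omitting $n+2$ hyperplanes in general position is degenerate. Fujimoto \cite{Fu} and Green \cite{Gr} bounded the dimension of such a curve, and Levin \cite{Le} found all the possible dimensions, for entire curves and for integral points, on the complement of an arbitrary set of hyperplanes. For $n=1$, R\'emoundos \cite{Re} proved that a $d$-valued algebroid function omitting $2d+1$ values is constant.

The natural common generalization is that $n+2d$ hyperplanes force algebraic degeneracy. In Vojta's dictionary, algebroid curves of degree $d$ correspond to integral points of degree $d$, and for these the threshold $n+2d$ is a case of Levin's General Siegel-type Conjectures \cite[\S 5.2]{Le2}. The same number comes from the second main theorem conjectured by Griffiths, together with the classical bound $N_{\mathrm{ram}}\leq (2d-2)T+O(1)$ for the ramification of an algebroid function.

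All the bounds known to us grow at least like the product $dn$. The Wronskian method (see Stoll \cite{St}) requires more than $n+1+n(n+1)(d-1)$ hyperplanes. Alternatively, one may view an algebroid curve as an entire curve in the $d$th symmetric power, where the hyperplanes give divisors meeting at most $dn$ at a time. By \cite[Corollary 3]{Le}, the curve is then constant if it omits $2dn+1$ hyperplanes (compare Ru \cite{Ru}). Results of this kind, including the recent sharp second main theorem of Ru and Wang \cite{RW}, apply only when there are more than $dn$ divisors. Symmetric powers of generic hypersurfaces of large degree have been studied by Cadorel, Campana, and Rousseau \cite{CCR}.

We replace the product $dn$ by the sum $n+O(d\log (2nd))$. This is the expected threshold up to a logarithmic factor in the second term. We are able to reach $n+2d$ itself only when $(n-2)(d-1)\leq 1$. We do not determine the intermediate dimensions, and our method says nothing new about integral points.

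The auxiliary functions in our proof are modeled on Habegger's proof of the bounded height theorem \cite{Ha}; the new point is that the constants can be taken polynomial in $r$. The approximation lemma adapts the trace estimate of Colding and Minicozzi \cite{CM} and Li \cite{Li}. The choice of radii is a variant of P\'olya peaks.

\section{Results}
A \emph{cover} of a domain $\Omega\subset \C$ is a Riemann surface $Y$, possibly disconnected, with a proper holomorphic map $\pi:Y\to \Omega$ having finite fibers. An \emph{algebroid curve of degree $d$} in a complex variety $U$ is a holomorphic map $f:Y\to U$, where $Y$ is a connected cover of $\C$ of degree $d$. We impose no condition on the growth of $f$ or on the ramification of $\pi$. We call $U$ \emph{degree $d$ quasi-hyperbolic} if one proper Zariski-closed subset of $U$ contains every nonconstant algebroid curve of degree at most $d$.

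Let $X$ be an irreducible complex projective variety of dimension $n\geq 1$. Let $D_1,\ldots,D_r$ be effective Cartier divisors on $X$, each having a positive multiple linearly equivalent to one fixed ample divisor. We assume that they are in general position, meaning that any $n+1$ of them have empty intersection. We put $U=X\backslash \bigcup D_i$. The basic example is that of hyperplanes, or hypersurfaces of any degrees, in $\PP^n$.

Our main theorems are the following.

\begin{theorem}
\label{main}
If $r\geq 2$ and $r\geq n+10^5d\log r$, then $U$ is degree $d$ quasi-hyperbolic.
\end{theorem}

We have not tried to optimize the constant. For small $n$ the next theorem, which we deduce from a theorem of Noguchi, Winkelmann, and Yamanoi \cite{NWY}, is stronger.

\begin{theorem}
\label{small}
If $r\geq \max\{n+2d,dn+1\}$, then $U$ is degree $d$ quasi-hyperbolic.
\end{theorem}

\begin{theorem}
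\label{generic}
Every algebroid curve of degree at most $d$ in the complement of $r\geq 2n+22d$ very general hyperplanes of $\PP^n$ is constant.
\end{theorem}

Here very general means outside a countable union of proper subvarieties of the parameter space. General position alone is not enough in Theorem \ref{generic}, since $2dn$ hyperplanes in general position may meet a line in only $2d$ points.

To compare the theorems with the examples, let $r_1(n,d)$ be the least $r$ such that the complement of any $r$ hyperplanes in general position in $\PP^n$ is degree $d$ quasi-hyperbolic. Let $r_0(n,d)$ be the least $r$ such that the complement of $r$ very general hyperplanes contains no nonconstant algebroid curve of degree at most $d$.

\begin{corollary}
We have
\begin{gather*}
n+2d\leq r_1(n,d)\leq n+\lceil 10^7d\log (2nd)\rceil,\\
2n+2d-1\leq r_0(n,d)\leq 2n+22d.
\end{gather*}
If $(n-2)(d-1)\leq 1$ then $r_1(n,d)=n+2d$. In particular, $r_1(2,d)=2d+2$.
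\end{corollary}

\begin{corollary}
Under the hypotheses of Theorem \ref{main} or \ref{small}, the nonconstant entire curves in $\Sym^dU$ lie in one proper Zariski-closed subset.
\end{corollary}

\begin{proof}[Proof of the corollaries]
If $r=n+\lceil 10^7d\log (2nd)\rceil$, then $r\leq (10^7+2)(2nd)^2$, so $\log r\leq 100\log (2nd)$ and Theorem \ref{main} applies. The other upper bounds are Theorems \ref{small} and \ref{generic}.

For the lower bounds, note that a line with $2d$ points removed has a proper map of degree $d$ to $\C^*$. Pulling back by the exponential shows that it is the image of an algebroid curve of degree at most $d$. If $r=n+2d-1$, a general line through the common point of $n$ of the hyperplanes meets their union in at most $2d$ points, and these lines sweep out a dense set. If $r=2n+2d-2$, take two disjoint sets of $n$ hyperplanes and join their common points. This line also meets the union in at most $2d$ points.

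Finally, let $g$ be a nonconstant entire curve in $\Sym^dU$. The normalization of $\{(z,P)\mid P\in g(z)\}$ is a cover of $\C$ of degree at most $d$, and one of its components is a nonconstant algebroid curve. So every cycle $g(z)$ meets the exceptional subset of $U$.
\end{proof}

\section{A Reformulation in the Torus}
We may replace the $D_i$ by multiples, so that they are cut out by sections of one ample line bundle. In all of our theorems $r>n$, so these sections define a finite morphism $X\to \PP^q$, where $q=r-1$. It suffices to treat the image. From now on, therefore,
\begin{equation}
\label{setup}
X\subset \PP^q \text{ meets no coordinate subspace of codimension } n+1,
\end{equation}
and $U=X\cap \TT$, where $\TT=(\C^*)^q$. It follows that the intersection of $X$ with $j$ coordinate hyperplanes has dimension at most $n-j$. Define
\begin{equation*}
w:U\to \R^q,\qquad w(x)=(\log |x_1/x_0|,\ldots,\log |x_q/x_0|).
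\end{equation*}
On $\R^q$ we use the maximum norm $\|\cdot\|$ and the corresponding distance.

The proof of Theorem \ref{main} sets two facts against each other. Where $w$ is close to a subspace of small dimension, a certain regular function on $U$ is very small (Lemma \ref{aux}). On a cover of a disc, $w$ is always close to such a subspace (Lemma \ref{approx}).

We begin with some notation; see \cite{Ful} for toric varieties and \cite{Sc} for mixed volumes. Let $\Delta=\conv(0,e_1,\ldots,e_q)$. Let $V$ be the mixed volume in $\R^q$, normalized by $V(\Delta[q])=1$, where $K[j]$ stands for $j$ copies of $K$. Given finitely many rational polytopes, choose a smooth projective toric variety $P$ whose fan refines their normal fans and the fan of $\PP^q$. Each of the polytopes $K$ defines a nef toric $\mathbb{Q}$-divisor $L_K$ on $P$. If $K$ is a lattice polytope, then $\mathcal{O}(L_K)$ is generated by the monomials with exponents in $K$. Let $\tilde{X}$ be the closure of $U$ in $P$.

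\begin{lemma}
\label{mixed}
We have $L_{K_1}\cdots L_{K_n}\cdot \tilde{X}=(\deg X)\,V(K_1,\ldots,K_n,\Delta[q-n])$.
\end{lemma}
\begin{proof}
Let $p:P\to \PP^q$ be the toric morphism. Over an orbit of codimension $j\geq 1$, the fibers of $p$ have dimension at most $j-1$, while $X$ meets this orbit in dimension at most $n-j$. So $p^{-1}(X)\backslash U$ has dimension less than $n$. It follows that $[\tilde{X}]=p^*[X]=(\deg X)L_\Delta^{q-n}$. Intersection numbers of nef toric divisors are the mixed volumes of their polytopes, and the formula follows.
\end{proof}

\begin{lemma}
\label{aux}
Let $\ell$ be a positive integer with $r\geq n+2\ell$, and let $A=12r^4$. There is a finite set $\Phi$ of functions of the form $\varphi=\beta\log |F|$, with $\beta>0$ and $F$ a nonzero regular function on $U$, having the following property. For each subspace $\Lambda\subset \R^q$ of dimension at most $\ell$, some $\varphi\in \Phi$ satisfies
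\begin{equation}
\label{auxineq}
\varphi\leq -\|w\|+A\dist(w,\Lambda)\quad \text{on } U.
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $\dim \Lambda=\ell$. Write a basis of $\Lambda$ as the columns of a matrix, and let $I$ be the set of rows of an $\ell\times \ell$ minor of largest absolute value. By Cramer's rule, $\Lambda$ has equations
\begin{equation*}
w_i=\sum_{j\in I}a_{ij}w_j\quad (i\notin I),\qquad |a_{ij}|\leq 1.
\end{equation*}
Put $\gamma=1/(6r^3)$. Choose integer multiples $b_{ij}\in [-1,1]$ of $\gamma/(2\ell)$ with $|a_{ij}-b_{ij}|\leq \gamma/(2\ell)$. Let $B$ be the simplex whose vertices are $0$ and the points $e_i-\sum_{j\in I}b_{ij}e_j$, $i\notin I$. Only finitely many simplices arise in this way. The support function $h_B(w)=\max_{a\in B}\langle a,w\rangle$ satisfies
\begin{equation}
\label{support}
h_B(w)\leq (\ell+1)\dist(w,\Lambda)+\frac{\gamma}{2}\|w\|.
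\end{equation}

Let $m_j=V(B[q-j],\Delta[j])$ and $c=q-n$. We claim that
\begin{equation}
\label{ratio}
0<m_{c+1}\leq 2eq\,m_c.
\end{equation}
Let $\Delta_I=\conv(0,e_j\mid j\in I)$. A linear map of determinant one fixes $\Delta_I$ and takes $B$ to $\conv(0,e_i\mid i\notin I)$. Hence
\begin{equation*}
m_\ell\geq V(B[q-\ell],\Delta_I[\ell])=1.
\end{equation*}
Since $\Delta$ contains a translate of a small multiple of $B$, we get $m_j>0$ for $\ell\leq j\leq q$. Both $B$ and $\Delta$ lie in $\Delta+[-1,1]^I$, which lies in a translate of $\Delta+2\ell\Delta_I$. As $\Delta_I\subset \Delta$ has dimension $\ell$, for every $j$ we have
\begin{equation*}
m_j\leq V((\Delta+2\ell\Delta_I)[q])\leq \sum_{s=0}^{\ell}\binom{q}{s}(2\ell)^s\leq (2q)^\ell\sum_{s=0}^{\ell}\frac{\ell^s}{s!}\leq (2eq)^\ell.
\end{equation*}
By the Alexandrov--Fenchel inequality, the ratios $m_{j+1}/m_j$ are nonincreasing for $j\geq \ell$. Therefore
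\begin{equation*}
(m_{c+1}/m_c)^{c+1-\ell}\leq m_{c+1}/m_\ell\leq (2eq)^\ell.
\end{equation*}
Since $c+1-\ell=r-n-\ell\geq \ell$, this proves \eqref{ratio}.

Let $B'=\conv(\pm e_1,\ldots,\pm e_q)$, so that $h_{B'}(w)=\|w\|$. A translate of $B'$ lies in $r\Delta$. By Lemma \ref{mixed} and \eqref{ratio},
\begin{equation*}
n\,L_B^{n-1}\cdot \gamma L_{B'}\cdot \tilde{X}\leq 2eqnr\gamma\, L_B^n\cdot \tilde{X}<L_B^n\cdot \tilde{X}.
\end{equation*}
Siu's criterion \cite[Theorem 2.2.15]{La} states that $L-L'$ is big whenever $L$ and $L'$ are nef $\mathbb{Q}$-divisors on an $n$-dimensional projective variety with $L^n>nL^{n-1}\cdot L'$. So $N(L_B-\gamma L_{B'})$ has a nonzero section on $\tilde{X}$ for some sufficiently divisible $N>0$. This section is a regular function $F$ on $U$. Locally on $\tilde{X}$, the product of $F$ with a monomial from $N\gamma B'$ is a regular multiple of a monomial from $NB$. Since $\tilde{X}$ is compact, after multiplying $F$ by a constant we have
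\begin{equation*}
\frac{1}{N}\log |F|\leq h_B(w)-\gamma\|w\|\quad \text{on } U.
\end{equation*}
By \eqref{support}, the function $\varphi=\frac{2}{\gamma N}\log |F|$ satisfies \eqref{auxineq}, because $2(\ell+1)/\gamma\leq A$. We choose one such function for each $B$.
\end{proof}

Let $\DD(z,t)$ denote the disc with center $z$ and radius $t$. For a cover $\pi:Y\to \Omega$ and a function $u$ on $Y$, let $\pi_*u(z)$ be the sum of $u$ over $\pi^{-1}(z)$, counted with multiplicity. If $u$ is subharmonic, then so is $\pi_*u$. The important feature of the next lemma is that the ramification of the cover does not appear in it.

\begin{lemma}
\label{approx}
Let $0<t_0<\cdots<t_s$, and suppose that $(t_i+t_{i-1})/(t_i-t_{i-1})\leq \kappa$ for all $i$. Let $\pi:Y\to \DD(0,R)$, $R>t_s$, be a cover of degree at most $d$. Let $v:Y\to \R^q$ be harmonic, with $\|v\|\leq M$ where $|\pi|\leq t_s$. For each positive integer $J$ there is a subspace $\Lambda\subset \R^q$ of dimension less than $J$ such that
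\begin{equation*}
\dist(v(y),\Lambda)\leq \sqrt{3dq}\left(\frac{d\kappa}{J}\right)^{s/2}M\quad \text{whenever } |\pi(y)|\leq t_0/2.
\end{equation*}
\end{lemma}
\begin{proof}
For each $z$, consider the quadratic form $P_z(a)=\pi_*(\langle a,v\rangle^2)(z)$ on $\R^q$. It is positive semidefinite of rank at most $d$, and for fixed $a$ it is subharmonic in $z$. Let $Q_i$ be its mean over the circle $|z|=t_i$. By the maximum principle and unique continuation, all the $Q_i$ have the same kernel $K=\{a\mid \langle a,v\rangle\equiv 0\}$. If $K$ has codimension less than $J$, we take $\Lambda=K^\perp$. Otherwise we regard the $Q_i$ as positive definite forms on $\R^q/K$.

For $|z|=t_{i-1}$, the Poisson inequality gives $P_z\leq \kappa Q_i$. As $P_z$ has rank at most $d$, its trace relative to $Q_i$ is at most $d\kappa$. Averaging over $z$, the same holds for $Q_{i-1}$. By the arithmetic-geometric mean inequality, the product of the $J$ largest eigenvalues of $Q_{i-1}$ relative to $Q_i$ is at most $(d\kappa/J)^J$.

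This product is the maximum, over all $J$-dimensional subspaces, of the ratio of the determinants of the two restricted forms. It is therefore submultiplicative, and the product of the $J$ largest eigenvalues of $Q_0$ relative to $Q_s$ is at most $(d\kappa/J)^{Js}$. So the $J$th largest eigenvalue is at most $(d\kappa/J)^s$. Hence $Q_0\leq (d\kappa/J)^sQ_s$ on a subspace $E\subset \R^q$ of codimension less than $J$.

Let $\Lambda=E^\perp$. If $a\in E$ has Euclidean length one and $|\pi(y)|\leq t_0/2$, then the Poisson inequality gives
\begin{equation*}
\langle a,v(y)\rangle^2\leq 3Q_0(a)\leq 3(d\kappa/J)^s\,dqM^2.
\end{equation*}
This bounds the Euclidean distance from $v(y)$ to $\Lambda$, and hence $\dist(v(y),\Lambda)$.
\end{proof}

The last lemma selects the scale at which we will work.

\begin{lemma}
\label{peak}
Let $T:\R\to [1,\infty)$ be continuous, nondecreasing, and unbounded. Let $Q>1$ and $k>0$. There exist $\tau$ and $\delta>0$, with $T(\tau)$ as large as we please, such that
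\begin{equation*}
T(\tau+\delta x)\leq 2Q^xT(\tau)\quad \text{for } |x|\leq k.
\end{equation*}
\end{lemma}
\begin{proof}
Choose $0<\eta<1/(k\log Q)$ so small that $(1-\eta x\log Q)^{-1/\eta}\leq 2Q^x$ for $|x|\leq k$. For $\lambda>0$, let $\tau$ minimize $t+\lambda T(t)^{-\eta}$ on $[0,\infty)$. As $T$ is unbounded, $\tau\to \infty$ when $\lambda\to \infty$. Put $\delta=\eta\lambda T(\tau)^{-\eta}\log Q$. If $\tau+\delta x\geq 0$, then minimality gives
\begin{equation*}
T(\tau+\delta x)^{-\eta}\geq T(\tau)^{-\eta}(1-\eta x\log Q),
\end{equation*}
which implies the required inequality. If $\tau+\delta x<0$, then $T(\tau+\delta x)\leq T(0)\leq Q^{-k}T(\tau)$ for large $\lambda$.
\end{proof}

\section{Proofs of Main Theorems}
We write $\av(g;E)$ for the area average of $g$ over a disc $E$, and $g^-=\max\{-g,0\}$. Once $\tau$ and $\delta$ have been chosen, for a function $g$ on $\C$ we put
\begin{equation*}
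g_\theta(\zeta)=g(e^{\tau+i\theta+\delta\zeta}),
\end{equation*}
and we let $\EE$ denote the average over $\theta\in [0,2\pi]$. Thus $\EE\, g_\theta(\zeta)$ is the mean of $g$ over the circle $\log |z|=\tau+\delta\operatorname{Re}\zeta$. The pullback of a cover of $\C$ by $\zeta\mapsto e^{\tau+i\theta+\delta\zeta}$ is a cover of the same degree, and $\pi_*$ commutes with this pullback.

\begin{proof}[Proof of Theorem \ref{main}]
The hypothesis implies that $r>10^6$ and $d\leq r$. Put
\begin{equation*}
Q=r^5,\qquad s=\lceil 367\log_2r\rceil,\qquad \ell=16ds.
\end{equation*}
Then $2\ell\leq 10^5d\log r\leq r-n$, so Lemma \ref{aux} gives a finite set $\Phi$. We may assume that each of its members satisfies \eqref{auxineq} for some $\Lambda$. Let $Z\subsetneq U$ be the union of the zero sets of the corresponding functions $F$. Suppose that $f:Y\to U$ is a nonconstant algebroid curve of degree at most $d$ which is not contained in $Z$.

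Consider the subharmonic function $H=\pi_*\|w\circ f\|$ on $\C$, and the finite set $\mathcal{U}$ of subharmonic functions $\pi_*(\varphi\circ f)$, $\varphi\in \Phi$. None of the latter is identically $-\infty$. After a translation of $\C$, we may assume that they are all finite at $0$. Let $T(t)-1$ be the mean of $H$ over $|z|=e^t$. Then $T$ is continuous and nondecreasing. It is also unbounded. Otherwise $H$ would be bounded, the symmetric functions of each $(x_i/x_0)\circ f$ over the fibers of $\pi$ would be bounded entire functions, and $f$ would be constant.

By \eqref{auxineq}, every $u\in \mathcal{U}$ satisfies
\begin{equation}
\label{upper}
u\leq AH.
\end{equation}
The circle means of $u$ are at least $u(0)$. So there is a constant $C_1$, depending on $f$ and $\Phi$, such that the mean of $G=\sum_{u\in \mathcal{U}}u^-$ over $|z|=e^t$ is at most $C_1T(t)$ for all $t$. Fix an integer $k\geq 72$ with
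\begin{equation}
\label{kchoice}
2C_1\,16^{k-3}Q^{1-k}\leq A/Q.
\end{equation}
Choose $\tau$ and $\delta$ by Lemma \ref{peak}, with $T_0=T(\tau)\geq 2$. For a disc $E$ contained in the half-plane $\operatorname{Re}\zeta\leq x$, where $|x|\leq k$, we then have
\begin{equation}
\label{means}
\EE\av(H_\theta;E)\leq 2Q^xT_0,\qquad \EE\av(G_\theta;E)\leq 2C_1Q^xT_0.
\end{equation}

We first show that none of the functions $u_\theta$ is very negative near $\zeta=-3$. The bound must not involve the size of $\Phi$, so we transport it from $\zeta=-k$ along a chain of discs. Fix $\theta$ and $u\in \mathcal{U}$, and put
\begin{equation*}
a_j=\av(u_\theta^-;\DD(-j,\tfrac12)),\qquad b_j(\theta)=\av(H_\theta;\DD(-j-1,3)).
\end{equation*}
If $p\in \DD(-j-1,\frac12)$, then $\DD(-j,\frac12)\subset \DD(p,2)\subset \DD(-j-1,3)$. By the sub-mean inequality and \eqref{upper},
\begin{equation*}
u_\theta(p)\leq \av(u_\theta;\DD(p,2))\leq \frac94Ab_j(\theta)-\frac{a_j}{16}.
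\end{equation*}
Averaging over $p$ gives $a_j\leq 16a_{j+1}+36Ab_j(\theta)$. By iteration,
\begin{equation}
\label{chain}
a_3\leq a(\theta):=16^{k-3}\av(G_\theta;\DD(-k,\tfrac12))+36A\sum_{j=3}^{k-1}16^{j-3}b_j(\theta).
\end{equation}
The function $a(\theta)$ does not depend on $u$. By \eqref{means} we have $\EE\, b_j\leq 2Q^{2-j}T_0$. Using \eqref{kchoice} and $Q\geq 32$, we obtain
\begin{equation}
\label{budget}
\EE\, a\leq \frac{145A}{Q}T_0=\frac{1740}{r}T_0.
\end{equation}

We next show that one of the functions $u_\theta$ must be very negative there. Put
\begin{equation*}
h(\theta)=\av(H_\theta;\DD(\tfrac12,\tfrac12)),\qquad m(\theta)=\av(H_\theta;\DD(0,72)).
\end{equation*}
By the monotonicity of $T$ and by \eqref{means},
\begin{equation}
\label{hm}
\EE\, h\geq T_0-1\geq T_0/2,\qquad \EE\, m\leq 2r^{360}T_0.
\end{equation}
The sub-mean inequality gives $H_\theta\leq 4m(\theta)$ for $|\zeta|\leq 36$. Apply Lemma \ref{approx} to $w\circ f$ on the pulled back cover, with $t_i=18+18i/s$, $\kappa=4s$, and $J=\ell$. We obtain a subspace $\Lambda_\theta$ of dimension less than $\ell$ such that
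\begin{equation*}
\dist(w\circ f,\Lambda_\theta)\leq 4\sqrt{3dq}\,2^{-s}m(\theta)\quad \text{over } \DD(0,9).
\end{equation*}
Take the member of $\Phi$ attached to $\Lambda_\theta$, and sum \eqref{auxineq} over the fibers. Since $4Ad\sqrt{3dq}\leq 84r^6$ and $2^{-s}\leq r^{-367}$, the corresponding $u\in \mathcal{U}$ satisfies
\begin{equation*}
u_\theta\leq -H_\theta+84r^{-361}m(\theta)\quad \text{on } \DD(0,9).
\end{equation*}
If $p\in \DD(-3,\frac12)$, then $\DD(\frac12,\frac12)\subset \DD(p,5)\subset \DD(0,9)$. Since $H\geq 0$, it follows that
\begin{equation*}
u_\theta(p)\leq \av(u_\theta;\DD(p,5))\leq -\frac{h(\theta)}{100}+84r^{-361}m(\theta).
\end{equation*}
We average over $p$ and compare with \eqref{chain}. This gives, for every $\theta$,
\begin{equation*}
\frac{h(\theta)}{100}\leq a(\theta)+84r^{-361}m(\theta).
\end{equation*}
Finally we average over $\theta$. By \eqref{budget} and \eqref{hm}, we find that $1/200\leq 1908/r$. This contradicts $r>10^6$.
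\end{proof}

For Theorem \ref{small} we need two known results. In what follows, a \emph{coset} is a translate of a subtorus.
\begin{enumerate}
\item[(a)] A normal variety $W$ which has a finite morphism to a torus and contains a Zariski-dense entire curve is isomorphic to a torus. Indeed, the image of $W$ is a coset by the logarithmic Bloch--Ochiai theorem \cite{No}. The Main Theorem of \cite{NWY} shows that $W$ has logarithmic Kodaira dimension zero. So $W$ is a finite \'etale cover of its image by \cite[Theorem 26]{Ka}.
\item[(b)] An irreducible subvariety $W\subset U$ is called anomalous if it lies in a coset $\Gamma\subset \TT$ with $\dim W>\max\{0,n+\dim \Gamma-q\}$. By a theorem of Bombieri, Masser, and Zannier \cite[Theorem 1.4]{BMZ}, the union of the anomalous subvarieties is Zariski-closed in $U$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{small}]
Let $Z$ be the closed set in (b). We first check that $Z\neq U$. Let $\Gamma$ be a subtorus of dimension $q-n$, and let $B$ be an $n$-dimensional lattice polytope of characters trivial on $\Gamma$. Then $V(B[n],\Delta[q-n])>0$, so $U\to \TT/\Gamma$ is generically finite and dominant by Lemma \ref{mixed}. Every subtorus contains, or is contained in, one of dimension $q-n$. So for every subtorus $\Gamma$, the fiber of $U\to \TT/\Gamma$ through a general point has dimension $\max\{0,n+\dim \Gamma-q\}$. Thus $Z$ lies in a countable union of proper closed subsets, and $Z\neq U$.

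Let $f:Y\to U$ be a nonconstant algebroid curve. We may assume that its degree is exactly $d$. Since $r>dn$, condition \eqref{setup} shows that the $r$ sections $\prod_{j=1}^dx_i(P_j)$ of the ample bundle $\mathcal{O}(1,\ldots,1)$ have no common zero on $X^d$. They define a finite morphism $\Sym^dX\to \PP^q$, and the preimage of $\TT$ is $\Sym^dU$. Let $W$ be the normalization of the Zariski-closure of the entire curve in $\Sym^dU$ given by $f$. The curve lifts to $g:\C\to W$, and $W$ is a torus by (a).

Let $W'\subset W\times U$ be the Zariski-closure of the image of $(g\circ \pi,f)$. It is irreducible and finite over $W$, with at most $d$ points in each fiber. It also dominates the Zariski-closure of $f(Y)$. At a general point of $W'$, the map to $W$ is \'etale and the map to $U$ has nonzero differential. The one-dimensional subtori of $W$ span its Lie algebra. So through this point there is an irreducible closed curve $C\subset W'$ which lies over a one-dimensional coset of $W$ and has nonconstant image in $U$.

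The normalization of $C$ is finite of degree at most $d$ over $\C^*$, so it has at most $2d$ points at infinity. Its units modulo constants therefore have rank at most $2d-1$. Hence the image of $C$ in $U$ lies in a coset of dimension at most $2d-1\leq q-n$, and it is anomalous. Thus $Z$ contains a dense subset of the Zariski-closure of $f(Y)$, and so $f(Y)\subset Z$.
\end{proof}

We turn to Theorem \ref{generic}, in which $X$ is a very general linear subspace of $\PP^q$. For $I\subset \{0,\ldots,q\}$, let
\begin{gather*}
\Omega_I=\{x\in X\mid x_j\neq 0 \text{ for } j\notin I\},\qquad X_I=\{x\in \Omega_I\mid x_i=0 \text{ for } i\in I\},\\
E_I=\Big\{a\in \R^{q+1}\,\Big|\, \sum a_i=0,\ a_i=0 \text{ for } i\in I\Big\}.
\end{gather*}
For $a\in E_I$, the function $u_a=\sum_{j\notin I} a_j\log |x_j|$ is pluriharmonic on $\Omega_I$. On $U$ it is the linear form $\sum_{i\geq 1}a_iw_i$ in $w$.

\begin{lemma}
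\label{arcs}
Let $r\geq 2n+\ell$, and let $X$ be a very general linear subspace. For every $I$ and every subspace $E\subset E_I$ of codimension at most $\ell$, there is no nonconstant holomorphic disc in $X_I$ on which all the $u_a$, $a\in E$, are constant.
\end{lemma}
\begin{proof}
Passing to $X_I$ lowers both $n$ and $r$ by $\#I$, which preserves the hypothesis. So we may take $I=\emptyset$.

We claim that no algebraic curve in $U$ lies in a coset of dimension at most $\ell$. Fix a subtorus $\Gamma$ of dimension $\ell$. A pair $(X,x)$ with $x\in X\cap \TT$ is the same as a point $x\in \TT$ together with an $n$-dimensional subspace of $\operatorname{Lie}\TT$, namely the tangent space of $x^{-1}X$ at the identity. The condition that this subspace meet $\operatorname{Lie}\Gamma$ nontrivially has codimension $q-n-\ell+1\geq n$. So a general $X$ has only finitely many points $x$ satisfying it, and hence contains no curve lying in a translate of $\Gamma$. There are countably many $\Gamma$, and the claim follows.

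Now suppose that a disc as in the statement exists. On it, the holomorphic functions $y_i=\log (x_i/x_0)$ span a complex vector space of dimension at most $\ell$ modulo constants. Let $h$ be their rank over $\mathbb{Q}$ modulo constants. Let $W$ be the Zariski-closure of the disc, and put $k=\dim W\geq 1$. Then $W$ lies in a coset of dimension $h$. Ax's theorem \cite[Theorem 3]{Ax} states that $\C(y_1,\ldots,y_q,e^{y_1},\ldots,e^{y_q})$ has transcendence degree at least $h+1$ over $\C$. Therefore $h+1\leq \ell+k$. Give general values to $k-1$ coordinates which are algebraically independent on $W$. This yields a curve in a coset of dimension $h-k+1\leq \ell$, contrary to the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Choose $X$ as in Lemma \ref{arcs}, with $\ell=22d$. Suppose that $f:Y\to U$ is a nonconstant algebroid curve of degree at most $d$. We will construct a closed positive current on $X$ whose existence contradicts the lemma. Below, $c$ and $C$ denote positive constants depending only on $f$ and $d$.

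Let $\rho=\frac12\log (1+\sum_{i\geq 1} |x_i/x_0|^2)$. Then $\omega=dd^c\rho$ extends to a K\"ahler form on $X$. We normalize $dd^c$ to be the Laplacian on $\C$. Put $S=\pi_*(\rho\circ f)$ and $H=\pi_*\|w\circ f\|$, and let $T(t)-1$ now be the mean of $S$ over $|z|=e^t$. We have $|w_i|\leq 2\rho-w_i$, and $\pi_*(w_i\circ f)$ is harmonic. So the circle means of $H$ are at most $CT(t)$. In particular, $T$ is unbounded.

Apply Lemma \ref{peak} with $Q=k=8$, and let $\sigma_\theta=dd^cS_\theta$. In the coordinate $\zeta=x+iy$, the measure $\EE\,\sigma_\theta$ is the product of $dy$ with the second derivative of the convex function $T(\tau+\delta x)$. Integrating over $[-2,0]\times [0,1]$, we find that
\begin{equation*}
\EE\,\sigma_\theta(\DD(0,3))\geq T(\tau)-2T(\tau-\delta)+T(\tau-2\delta)\geq T(\tau)/2.
\end{equation*}
On the other hand, $M=T(\tau)+\sup_{\DD(0,4)}H_\theta$ has average at most $CT(\tau)$, by the sub-mean inequality. So for some $\theta$ the measure $\sigma=\sigma_\theta$ satisfies $\sigma(\DD(0,3))\geq cM$. Since $0\leq S_\theta\leq CM$ on $\DD(0,4)$, we also have $\sigma(\DD(0,\frac72))\leq CM$. Here $M$ may be taken as large as we please. We continue to write $\pi$ and $f$ for the maps on the pulled back cover.

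For a positive integer $\nu$, let $t_i=\frac14(\frac45)^{\nu-i}$ for $0\leq i\leq \nu$, and let $\epsilon=t_0/4$. For each $\nu$, make the above choices with $\epsilon^4M\geq \nu$. By the pigeonhole principle, there is a point $z\in \DD(0,3)$ with $\sigma(\DD(z,\epsilon))\geq c\epsilon^2M$. Apply Lemma \ref{approx} with center $z$, $\kappa=9$, and $J=22d$. Since $\sqrt{9/22}<(4/5)^2$, we obtain subspaces $\Lambda_\nu$ of dimension less than $22d$ such that
\begin{equation}
\label{flat}
\dist(w\circ f,\Lambda_\nu)=o(\epsilon^2M)\quad \text{over } \DD(z,2\epsilon),\quad \text{as } \nu\to \infty.
\end{equation}

Fix a smooth function $0\leq \psi_0\leq 1$, equal to $1$ on $\DD(0,1)$ and supported in $\DD(0,2)$. Put $\psi=\psi_0((\pi-z)/\epsilon)$ and $m_\nu=\int \psi f^*\omega\geq c\epsilon^2M$. Then
\begin{equation*}
\Theta_\nu(\alpha)=\frac{1}{m_\nu}\int \psi f^*\alpha
\end{equation*}
defines a positive current on $X$ of bidimension $(1,1)$ and mass one. The $L^2$ norm of $d\psi$ and the total mass of $dd^c\psi$ are bounded independently of $\nu$. For a smooth $1$-form $\eta$, Stokes' theorem and the Cauchy--Schwarz inequality give
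\begin{equation*}
\Theta_\nu(d\eta)=O(\sqrt{M}/m_\nu)=O((\epsilon^4M)^{-1/2}).
\end{equation*}
So a subsequence of the $\Theta_\nu$ converges to a closed positive current $\Theta$ of mass one.

For $a\in E_I$, consider the smooth semipositive form
\begin{equation*}
\alpha_a=dd^c\sqrt{1+u_a^2}=(1+u_a^2)^{-3/2}du_a\wedge d^cu_a
\end{equation*}
on $\Omega_I$. If $a$ has length one and annihilates $\Lambda_\nu$, then \eqref{flat} gives, uniformly in $a$,
\begin{equation*}
\int \psi f^*\alpha_a=\int \sqrt{1+(u_a\circ f)^2}\,dd^c\psi=O(1)+o(\epsilon^2M)=o(m_\nu).
\end{equation*}
Pass to a subsequence so that, for each $I$, the annihilators of $\Lambda_\nu$ in $E_I$ converge to a subspace $E_I'$. It has codimension less than $22d$. Since $\alpha_a$ is semipositive and depends continuously on $a$, we conclude that
\begin{equation}
\label{directed}
\Theta\wedge \alpha_a=0\quad \text{on } \Omega_I,\quad \text{for all } a\in E_I'.
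\end{equation}

Let $W\subset X$ be an irreducible closed subvariety of least dimension on which $\Theta$ has positive mass. We use three standard facts (see \cite[Chapter III]{De}). A closed positive current of bidimension $(1,1)$ has no point masses, so $\dim W\geq 1$. The restriction $\mathbf{1}_W\Theta$ is closed, by the Skoda--El Mir theorem. Along the smooth locus of $W$, this restriction is a positive current on the manifold $W$ itself, by the support theorem.

Let $I$ be the set of indices $i$ for which $x_i$ vanishes on $W$. The algebraic $1$-forms $\partial u_a$, $a\in E_I'$, span the cotangent spaces of $W$ on a smooth dense Zariski-open set $W^\circ\subset W\cap X_I$. For otherwise they would annihilate a nonzero local holomorphic vector field on $W$, and an integral curve of this field would contradict Lemma \ref{arcs}. So the sum of the $\alpha_a$ over a basis of $E_I'$ is positive definite on $W^\circ$. By \eqref{directed}, $\Theta$ has no mass on $W^\circ$. By the minimality of $W$, it has no mass on $W\backslash W^\circ$ either. This contradicts the choice of $W$.
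\end{proof}

\end{document}
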